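\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sZ}{\mathsf Z}
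\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\NS}{NS}

\begin{document}
\title{The BPS Lie algebra of a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the BPS Lie algebra of coherent sheaves on a projective K3 surface is isomorphic to a subalgebra of Borcherds' Lie algebra of physical states for the lattice $\mathrm{II}_{21,5}$, namely the sum of the root spaces of the effective Mukai vectors. This is a mathematical form of a proposal of Harvey and Moore. We also identify the affinized BPS Lie algebra with an explicit Lie algebra of vertex operators. As a consequence, we obtain a PBW theorem with explicit commutation relations for the cohomological Hall algebra of semistable sheaves. For one-dimensional sheaves of a fixed slope, the BPS Lie algebra is a subalgebra of the fake monster Lie algebra.
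\end{abstract}
\maketitle

\section*{Introduction}
The PBW theorem for affine Yangians \cite{YZ,GRW} can be read as a statement about a symplectic surface. The preprojective algebra of an affine ADE quiver is derived equivalent to the minimal resolution of a Kleinian singularity, and its cohomological Hall algebra (COHA) is a half of the affine Yangian \cite{YZ,DPSSV}. The classical limit is the enveloping algebra of a Lie algebra $\mathfrak t^+$ of toroidal type. The approach of \cite{YZ} is through a residue pairing, and that of \cite{GRW} is through vertex operators.

The COHA of coherent sheaves on a projective surface is defined in \cite{KV}. As far as we know, it has been computed only for zero-dimensional sheaves \cite{MMSV}. The case of a K3 surface is one of the origins of the subject \cite{KS}. Harvey and Moore \cite{HM} proposed that the homology groups of moduli spaces of sheaves on a K3 surface form an algebra, and that string duality identifies it with an algebra of vertex operators. The numerical evidence is that the same dimensions occur in G\"ottsche's formula \cite{Go} and in the no-ghost theorem \cite{GT}. The first algebra now has a rigorous definition, the BPS Lie algebra. For a fixed reduced Hilbert polynomial it is a half of a generalized Kac--Moody algebra \cite{DHS}. Davison--Hennecart--Kinjo--Schiffmann--Vasserot \cite{DHKSV} construct it for all coherent sheaves at once, together with its affinization.

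We determine these Lie algebras, including the brackets between different slopes and the action of tautological classes. A residue formula for Quot schemes makes the affinized BPS Lie algebra act by vertex operators on the vertex algebra of the Mukai lattice. The no-ghost theorem makes Borcherds' Lie algebra act on the same space. We show that the two actions have the same image. A K3 surface has no torus action, so there is no parameter $\hbar$ here.

The results of \cite{DHKSV,DHS} and Markman's theorems \cite{Ma1,Ma2} are inputs to the proof. The geometric form of the vertex algebra is due to Joyce \cite{J} and Gross \cite{Gr}, and physical states appear in the study of moduli of sheaves in \cite{BLM}. Our comparison of two framings is modeled on the master spaces of Mochizuki \cite{Mo} and Joyce \cite{J}. The recursion for Hilbert schemes is that of \cite{EGL}. The bundles in \S\ref{sub:frame} are pullbacks of supernatural bundles in the sense of \cite{ES}.

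The two algebras are recalled in \S\ref{sec:1}, and the results are stated in \S\ref{sub:main}. The vertex representation is constructed in \S\ref{sec:2}. In \S\ref{sec:3} we compare physical states with the homology of smooth moduli spaces. The image of the vertex representation is determined in \S\ref{sec:4}.

\section{The Hall algebra and the physical states}\label{sec:1}
Let $S$ be a complex projective K3 surface with a very ample class $H$. Homology has complex coefficients. We equip $\Lambda=H^*(S,\Z)$ with the form
\[
((r,c,s),(r',c',s'))=rs'+r's-c\cdot c',
\]
so that Mukai vectors satisfy $(v(E),v(E'))=\chi(E,E')$. This is an even unimodular lattice of signature $(20,4)$. Put $\fh=\Lambda\otimes\C$, $\delta=(0,0,1)$ and $\delta^*=(1,0,0)$. Let $\Lambda^+$ be the set of Mukai vectors of nonzero coherent sheaves. Fix a bimultiplicative sign $\eps$ on $\Lambda$ with $\eps(v,v)=(-1)^{(v,v)/2}$.

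\subsection{The cohomological Hall algebra}
\subsubsection{Tautological classes}
Let $\D$ be the polynomial algebra on symbols $p_i(\gamma)$ of degree $i\geq1$, linear in $\gamma\in\fh$. Let $\Delta$ be the coproduct for which they are primitive. We identify $\fh$ with complexified topological K-theory by the Mukai vector. A family $\cE$ of complexes of class $v$ maps $\D$ to the cohomology of its base by
\[
p_i(\gamma)\mapsto i!\,\ch_i\RHom(\gamma,\cE).
\]
When $v$ is given, we put $p_0(\gamma)=(\gamma,v)$ and define a derivation $\partial$ by $\partial p_i(\gamma)=ip_{i-1}(\gamma)$. Tensoring $\cE$ with a line bundle of class $t$ on the base acts as $e^{t\partial}$.

For $v\neq0$, choose $\gamma_v$ with $(\gamma_v,v)=1$ and put $u=p_1(\gamma_v)$. Then
\[
\D=\D_v[u],\qquad \D_v:=\ker\partial .
\]
For a class of the form $\cF=\RHom(\cK,\cE)$, of rank $n$, we define
\[
e(\cF)=\sum_{i\geq0}c_i(\cF e^{-u})\,u^{n-i}.
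\]
Here $c_i(\cF e^{-u})$ is computed from the Chern character $\ch(\cF)e^{-u}$. It is a polynomial in elements of $\D_v$ and tautological classes of $\cK$.

\subsubsection{The BPS Lie algebra}
Let $\fM_v$ be the derived stack of coherent sheaves of class $v$. Let $\fM^{ss}_v$ be the Gieseker semistable locus and $M_v$ its moduli space. The COHA is $\cH=\C\oplus\bigoplus_{v\in\Lambda^+}H_*^{BM}(\fM_v)$. For $x$ of degree $v$ and $x'$ of degree $w$, the product $x*x'$ is $\eps(v,w)$ times the pull-push of $x\boxtimes x'$ through the stack of extensions, with $x$ placed on the subsheaf \cite{KV}. Gysin pullbacks along quasi-smooth maps are those of \cite{Kh}. Semistable sheaves with reduced Hilbert polynomial $p$ give an algebra $\cH^{ss}(p)$ in the same way. We write $\Lambda^+_p\subset \Lambda^+$ for the set of classes with reduced Hilbert polynomial $p$.

The algebra $\D$ acts on $H_*^{BM}(\fM_v)$. Pullback along the action $\fM_v\times B\C^*\to\fM_v$ has the form $e^{t\partial}$, for an operator $\partial$ with $[\partial,f]=\partial f$ for $f\in\D$.

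\begin{theorem}[\cite{DHKSV}]\label{thm:input}
The direct sum of sheaves induces a (completed) coproduct on $\cH$, whose primitive elements form a Lie superalgebra $\hg=\bigoplus_{v\in\Lambda^+}\hg_v$ under the commutator.
\begin{enumerate}
\item For any polarization, restriction to $\fM_v^{ss}$ identifies $\hg_v$ with the subspace $H^*_{BPS}(M_v)\otimes H^*(B\C^*)$ of $H^{BM}_*(\fM_v^{ss})$.
\item Restriction induces $U(\bigoplus_{v\in\Lambda_p^+}\hg_v)\cong\cH^{ss}(p)$.
\item For an effective curve class $\beta$ and $v=(0,\beta,s)$, the dimension of $H^*_{BPS}(M_v)$ does not depend on $s$.
\end{enumerate}
\end{theorem}

Being induced by the direct sum, the coproduct intertwines $f\in\D$ with $\Delta f$, and $\partial$ with $\partial\otimes1+1\otimes\partial$. So $\hg_v$ is stable under $\D$ and $\partial$. Since $[\partial,u]=1$, we have
\[
\hg_v=\fg_v[u],\qquad \fg_v:=\hg_v\cap\ker\partial\cong H^*_{BPS}(M_v).
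\]
The space $\fg_v$ is a finite-dimensional graded $\D_v$-module. The sum $\fg=\bigoplus_v\fg_v$ is the \emph{BPS Lie algebra}, and $\hg$ is its \emph{affinization}. If all semistable sheaves of class $v$ are stable, then $\hg_v\cong H_*^{BM}(\fM^{ss}_v)$ and $\fg_v\cong H_*(M_v)$. In that case $H_0(M_v)$ lies in Borel--Moore degree $-2$.

\subsection{The Lie algebra of physical states}
\subsubsection{The lattice vertex algebra}
Let $V=\bigoplus_{v\in\Lambda}V_v$ be the vertex algebra of $(\Lambda,\eps)$. We identify the Fock space $V_v$ with the graded dual of $\D$, the vector $e^v$ being the augmentation. For $i>0$, the Heisenberg operator $\gamma_i$ is the transpose of multiplication by $p_i(\gamma)$, and $\gamma_{-i}$ is the transpose of the derivation $p_j(\gamma')\mapsto i\delta_{ij}(\gamma,\gamma')$. The translation operator $T=L_{-1}$ is the transpose of $\partial$.

For $a\in V_v$ and $b\in V_w$, the usual normally ordered formula for $Y(a,z)=\sum_ja_{(j)}z^{-j-1}$ becomes \cite{J,Gr}
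\begin{equation}\label{eq:Y}
\langle Y(a,z)b,f\rangle=\eps(v,w)\Big\langle a\otimes b,\ \sum_ic_i(\cW)z^{(v,w)-i}\,(e^{z\partial}\otimes1)\Delta f\Big\rangle .
\end{equation}
Here $\cW=\RHom(\cE_2,\cE_1)$. Explicitly, $\ch\cW=\sum\frac{(-1)^j}{i!j!}p_i(\gamma_\alpha)\otimes p_j(\gamma^\alpha)$, for dual bases $\gamma_\alpha,\gamma^\alpha$ of $\fh$.

For $v\ne0$, put $W_v=V_v/TV_v$. This is the graded dual of $\D_v$. The product $a_{(0)}b$ is a Lie bracket on $V/TV$. For $a\in W_v$, let $\dot a\in V_v$ be the lift that vanishes on $u\D$, and write $au^j$ for the operator $\dot a_{(j)}$. The modes $a_{(j)}$ with $a\in V_v$ and $j\geq0$ span $W_v[u]$; the proof of Theorem~\ref{thm:hom} shows that $W_v[u]$ acts faithfully. The bracket on $\bigoplus_{v\in\Lambda^+}W_v[u]$ is
\begin{equation}\label{eq:comm}
[a_{(i)},b_{(j)}]=\sum_{n\geq0}\binom in(a_{(n)}b)_{(i+j-n)}.
\end{equation}
With the pairing extended linearly in $u$, formula \eqref{eq:Y} gives
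\begin{equation}\label{eq:mode}
\langle Xb,f\rangle=\eps(v,w)\Res_u\langle X\otimes b,\ e(\cW)\Delta f\rangle,\qquad X\in W_v[u],
\end{equation}
where $\Res_u$ is the coefficient of $u^{-1}$.

\subsubsection{The no-ghost theorem}
Let $\widetilde\Lambda=\Lambda\oplus\Z k\oplus\Z l$, with $(k,k)=(l,l)=0$ and $(k,l)=1$. This is the lattice $\mathrm{II}_{21,5}$. Extend $\eps$ by $\eps(l,k)=-1$, and by $1$ on the other new pairs of generators. The vertex algebra $\widetilde V$ of $\widetilde\Lambda$ has Virasoro operators $\widetilde L_n$ of central charge $26$.

Let $P_\nu\subset\widetilde V_\nu$ be the space of primary vectors of weight $1$. Let $\fB_\nu$ be its quotient by the radical of the contravariant form. Then $\fB=\bigoplus_\nu\fB_\nu$ is a Lie algebra under $a_{(0)}b$ \cite{B}. The same construction for $\mathrm{II}_{25,1}$ gives the fake monster Lie algebra.

The no-ghost theorem \cite{GT,B} states that
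\begin{equation}\label{eq:p24}
\dim\fB_\nu=p_{24}(1-(\nu,\nu)/2)\quad(\nu\ne0),\qquad \sum_n p_{24}(n)q^n=\prod_{i\geq1}(1-q^i)^{-24}.
\end{equation}
It also states that, if $(\nu,k)\neq0$, the subspace of $P_\nu$ killed by all $k_n$ with $n>0$ maps isomorphically onto $\fB_\nu$. These statements concern a single complex Fock space, so the signature plays no role. We put
\[
\fB^+=\bigoplus_{v\in\Lambda^+}\fB_v .
\]

\subsection{The main theorems}\label{sub:main}
\begin{thm}\label{thm:A}
For every projective K3 surface, $\fg\cong\fB^+$ as Lie algebras. More precisely:
\begin{enumerate}
\item There is an injective Lie algebra map $\sigma:\fB^+\to\bigoplus_{v\in\Lambda^+}W_v$. Each $\fb_v:=\sigma(\fB_v)$ is a $\D_v$-submodule of $W_v$.
\item There is a $\D$-linear isomorphism of Lie algebras
\[
\rho:\hg\xrightarrow{\ \sim\ }\bigoplus_{v\in\Lambda^+}\fb_v[u],
\]
where the bracket on the right is \eqref{eq:comm}. It maps $\fg_v$ onto $\fb_v$.
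\end{enumerate}
\end{thm}

The next statement follows from Theorems~\ref{thm:A} and \ref{thm:input}(2), together with \eqref{eq:comm}.

\begin{cor}\label{cor:pbw}
The algebra $\cH^{ss}(p)$ is the enveloping algebra of $\bigoplus_{v\in\Lambda_p^+}\fb_v[u]$. For the filtration by the degree in $u$, its associated graded algebra is the enveloping algebra of the current algebra $\big(\bigoplus_{v\in\Lambda_p^+}\fB_v\big)\otimes\C[u]$.
\end{cor}

\begin{cor}\label{cor:monster}
The BPS Lie algebra of one-dimensional sheaves of a fixed slope is isomorphic to a subalgebra of the fake monster Lie algebra which is a sum of root spaces.
\end{cor}

Suppose that $S$ is elliptic, with a fibre $\bigcup_iC_i$ of affine ADE type. The classes $\alpha_i=(0,C_i,0)$ have the affine Cartan matrix as Gram matrix, and $\rho(\hg_{\alpha_i})$ is spanned by the modes $(e^{\alpha_i})_{(j)}$, $j\geq0$. These are the operators by which the generators of $\mathfrak t^+$ act in the classical vertex representation.

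\section{The vertex representation}\label{sec:2}
\subsection{Preliminaries on framings}\label{sub:frame}
Call a torsion-free sheaf $K$ \emph{$r$-admissible} if it has no nonzero endomorphism of rank at most $r$. Direct summands inherit this property, and it is automatic for $r=0$. If $E$ is a quotient of such a $K$ of rank at most $r$, then $\Ext^2(K,E)=\Hom(E,K)^*=0$.

Let $v$ have rank $r$, and let $\cK$ be a flat family of $r$-admissible sheaves over a projective scheme $B$. The relative Quot scheme $\Quot(\cK,v)$ of quotients of class $v$ is projective. We regard it as an open substack of the derived total space of $\RHom(\cK,\cE)$. Then
\[
\pi:\Quot(\cK,v)\to\fM_v\times B
\]
is quasi-smooth, of relative virtual dimension $(v(\cK),v)$.

Choose a finite map $S\to\mathbb P^2$ given by three sections of $\cO(H)$. Let $F$ be the pullback of $T_{\mathbb P^2}(-1)$, and put
\[
G_{m,d}=(\Sym^dF)^\vee(-mH)=(\Sym^dF)(-(m+d)H).
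\]
If $h$ is the Hilbert polynomial of $v$, the Euler sequence gives
\[
(v(G_{m,d}),v)=\tbinom{d+2}2h(m)-\tbinom{d+1}2h(m-1).
\]
We say that $m$ is \emph{large for $v$} if this tends to $+\infty$ with $d$. This holds for $m\gg0$, and it holds whenever $h(m)>h(m-1)$. Degrees of sheaves are taken with respect to $H$.

\begin{lemma}\label{lem:gap}
A subsheaf of $G_{m,d}$ of rank $n$ has degree at most $(\binom n2-n(m+d))H^2$. A quotient of rank $n$ has degree at least $-(\binom n2+nm)H^2$.
\end{lemma}
\begin{proof}
By duality, it is enough to show that a subsheaf $A\subset\Sym^dF$ of rank $n$ has degree at most $\binom n2H^2$. Let $\varpi:\mathbb P(F)\to S$ be the bundle of rank one quotients, with tautological class $\xi$. This class is globally generated by three sections. So it is nef and $\xi^3=0$, while $\varpi_*\xi^2=H$.

The relative canonical class is $H-2\xi$. The fibrewise Wronskian of $A$ is nonzero, so the class $nd\,\xi+\binom n2(H-2\xi)-c_1(A)$ is effective or zero. Intersecting it with $\xi^2$ gives the bound.
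\end{proof}

\begin{lemma}\label{lem:adm}
Fix $r,m,m'$ and $w\in\Lambda^+$. For $d,d'\gg0$, the sheaf $G_{m,d}\oplus G_{m',d'}$ is $r$-admissible. So is $K\oplus G_{m,d}$, for the kernel $K$ of any surjection from $G_{m,d}$ to a sheaf of class $w$.
\end{lemma}
\begin{proof}
A quotient of $K$ extends, by pushout, to a quotient of $G_{m,d}$ whose class is larger by $w$. So by Lemma~\ref{lem:gap}, the quotients of rank at most $r$ of all these summands have degree bounded below, independently of $d,d'$. The degrees of their nonzero subsheaves of rank at most $r$ tend uniformly to $-\infty$. The image of a nonzero map of rank at most $r$ between two summands would be of both kinds.
\end{proof}

\subsection{The residue formula}
Fix $v\in\Lambda^+$ of rank $r$. Choose $N$ such that the elements of $\D_v$ of degree greater than $N$ kill $\fg_v$. Let $G$ be an $r$-admissible sheaf with $n=(v(G),v)>N$. Put $\cG=\RHom(G,\cE)$ and
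\[
g(u)=\sum_{i\leq N}c_i(\cG e^{-u})u^{n-i-1}\in\D_v[u].
\]
Thus $g(u)$ acts on $\hg_v$ as $e(\cG)/u$. Define
\[
\tr_G(x)=\int_{\Quot(G,v)}\pi^!(g(u)x),\qquad x\in\fg_v .
\]
This linear form vanishes outside Borel--Moore degree $-2$.

\begin{prop}\label{prop:res}
Let $\cK$ be a flat family of sheaves over a projective scheme $B$, such that $\cK_b\oplus G$ is $r$-admissible for all $b\in B$. Put $\cF=\RHom(\cK,\cE)$. For $x\in\hg_v$ and $y\in H_*(B)$,
\[
\int_{\Quot(\cK,v)}\pi^!(x\boxtimes y)=\Big(\tr_G\otimes\int_B\Big)\Res_u\big(e(\cF)^{-1}(x\boxtimes y)\big).
\]
\end{prop}
\begin{proof}
Write $e(\cF)^{-1}(x\boxtimes y)=\sum_jz_ju^j$, with $z_j\in\fg_v\otimes H_*(B)$. The sum is finite.

Let $\C^*$ act on $\widetilde Q=\Quot(\cK\oplus G,v)$ by scaling $G$, with equivariant parameter $t$. The universal quotient is equivariant, so it defines a quasi-smooth map $\widetilde\pi:[\widetilde Q/\C^*]\to\fM_v\times B$. Put
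\[
\zeta=g(u-t)\,\widetilde\pi^!(x\boxtimes y).
\]
Since $\widetilde Q$ is projective, $\int\zeta$ is a polynomial in $t$.

After inverting $t$, the localization theorem writes $\zeta$ uniquely as a sum of classes on the fixed loci $\Quot(\cK,v')\times\Quot(G,v'')$, where $v'+v''=v$. On such a locus the universal quotient is $\cE'\oplus\cE''e^t$. We compute the coefficient of $t^{-1}$ in the integral of each summand.

Suppose $v',v''\neq0$. Choose $\gamma$ with $(\gamma,v')(\gamma,v'')\neq0$. The element $(\gamma,v)p_2(\gamma)-p_1(\gamma)^2$ lies in $\D_v$, so a power of it kills $\zeta$. It restricts to the fixed locus as $(\gamma,v')(\gamma,v'')t^2$ plus a nilpotent class, which is invertible. Hence this summand is zero.

For the other two loci we use the following fact. Let $U=[U_0\to U_1]$ be a complex of vector bundles of nonzero weight on a fixed scheme. Then the Gysin pullback of a class $z$ to the total space of $U$ localizes to $z/e(U)$. To see this, push it forward to the total space of $U_0$, where it becomes the pullback of $e(U_1)z$.

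Suppose $v''=0$. The open subset of $\widetilde Q$ on which $\cK\to\cE$ is surjective is the total space of $\cG e^{-t}$ over $\Quot(\cK,v)$. The Euler class of $\cG e^{-t}$ acts on $\pi^!(x\boxtimes y)$ as $(u-t)g(u-t)$. So the integral is $\int(u-t)^{-1}\pi^!(x\boxtimes y)$, and its coefficient of $t^{-1}$ is $-\int\pi^!(x\boxtimes y)$.

Suppose $v'=0$. The open subset on which $G\to\cE$ is surjective is the total space of $\RHom(\cK,\cE''e^t)$ over $\Quot(G,v)\times B$. The twist by $e^t$ replaces $u$ by $u+t$, and it fixes $\D_v$ and $\fg_v$. So the integral is
\[
\sum_j\int_{\Quot(G,v)\times B}\pi^!\big(g(u)(u+t)^jz_j\big),
\]
expanded in $t^{-1}$. The coefficient of $t^{-1}$ in $(u+t)^j$ is $\delta_{j,-1}$, so this locus contributes $(\tr_G\otimes\int_B)z_{-1}$.

The contributions add up to zero, which is the assertion.
\end{proof}

Let $G'$ be a second sheaf satisfying the conditions imposed on $G$, with $G\oplus G'$ $r$-admissible. Taking $\cK=G'$ in Proposition~\ref{prop:res} gives $\tr_{G'}=\tr_G$. By Lemma~\ref{lem:adm}, the form $\tr_{G_{m,d}}$ is therefore the same for all $m$ large for $v$ and all $d$ sufficiently large in terms of $m$. We denote it by $\tr$.

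\subsection{The statement}
Define $\rho:\fg_v\to W_v$ by
\[
\langle\rho(x),f\rangle=\tr(fx),\qquad f\in\D_v ,
\]
and extend it to a $\D$-linear map $\hg_v\to W_v[u]$. It vanishes on odd classes.

For a family $\cK$ of class $\kappa$ over $B$ and $y\in H_*(B)$, let $[\cK,y]\in V_{-\kappa}$ be the functional $f\mapsto\int_Bf(-\cK)y$. Let $\cK'$ be the universal kernel on $\Quot(\cK,v)$. In K-theory $-\cK'=\cE-\cK$, and $e(\cF)^{-1}=e(\RHom(-\cK,\cE))$. Hence Proposition~\ref{prop:res} and \eqref{eq:mode} give
\begin{equation}\label{eq:hecke}
[\cK',\pi^!(x\boxtimes y)]=\eps(v,\kappa)\,\rho(x)[\cK,y],
\end{equation}
whenever the proposition applies with $\tr_G=\tr$.

\begin{theorem}\label{thm:hom}
The map $\rho:\hg\to\bigoplus_{v\in\Lambda^+}W_v[u]$ is a homomorphism of Lie superalgebras.
\end{theorem}
\begin{proof}
Let $x\in\hg_v$ and $x'\in\hg_w$. Take $G=G_{m,d}$, with $m$ large for $v$, $w$ and $v+w$, and with $d\gg0$. Put $\lambda=v(G)$. For $z\in H_*^{BM}(\fM_{v+w})$, put $\Psi(z)=[\cK',\pi^!z]$, computed on $\Quot(G,v+w)$.

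Pull back the stack of extensions along $\Quot(G,v+w)\to\fM_{v+w}$. The result classifies an exact sequence $0\to A\to E\to A'\to0$, with $A$ of class $v$, together with a surjection $G\to E$. Equivalently, it classifies a surjection $G\to A'$ and a surjection from its kernel to $A$. So it is the derived scheme $\Quot(\cK'',v)$, where $\cK''$ is the universal kernel over $\Quot(G,w)$.

By Lemma~\ref{lem:adm}, we may apply \eqref{eq:hecke} to $G$ and then to $\cK''$. Base change and functoriality of Gysin maps give
\[
\Psi(x*x')=\eps(v+w,\lambda)\,\rho(x)\rho(x')e^{-\lambda}.
\]
Since $[x,x']\in\hg_{v+w}$, formula \eqref{eq:hecke} also gives $\Psi([x,x'])=\eps(v+w,\lambda)\rho([x,x'])e^{-\lambda}$. Therefore
\[
X=\rho([x,x'])-[\rho(x),\rho(x')]\in W_{v+w}[u]
\]
kills $e^{-\lambda}$ for all large $d$.

By \eqref{eq:mode}, this means that $\Res_u\langle X,e(\cG)^{-1}f\rangle=0$ for all $f\in\D$. Only finitely many degrees of $\D_{v+w}$ pair nontrivially with $X$, and the rank of $\cG$ tends to infinity with $d$. So for any $f_0\in\D_{v+w}$ and $j\geq0$, we may take for $f$ a truncation of $e(\cG)f_0u^{-j-1}$. This shows that the coefficient of $u^j$ in $X$ vanishes on $f_0$. Hence $X=0$.
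\end{proof}

\section{Physical states and smooth moduli spaces}\label{sec:3}
Call $v=(r,c,s)\in\Lambda^+$ \emph{coprime} in each of the following cases: $v=\delta$; $r>0$ and $\gcd(r,s)=1$; $r=0$, $c\neq0$, $s\neq0$ and $\gcd(c\cdot H,s)=1$. Semistable sheaves of such a class are stable, and $M_v$ is a fine moduli space. Integration of tautological classes defines a map $H_*(M_v)\to W_v$.

\begin{theorem}[\cite{Y,Ma1,Ma2}; see also \cite{O}]\label{thm:markman}
Let $v$ be coprime. If $(v,v)>2$, then $M_v$ is empty. Otherwise it is smooth, projective and connected, and $\D_v\to H^*(M_v)$ is surjective. If $v'$ is also coprime, every $g\in O(\fh)$ with $gv=v'$ carries $[M_v]\in W_v$ to $[M_{v'}]\in W_{v'}$.
\end{theorem}

For $(v,v)=0$, the last assertion follows from Mukai's equivalence $D^b(S)\cong D^b(M_v)$. For $(v,v)=2$ it is trivial. In this section we prove the following statement, which contains Theorem~\ref{thm:A}(1).

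\begin{theorem}\label{thm:sigma}
There are injective maps $\sigma:\fB_v\to W_v$, for $v\in\Lambda\setminus0$, which preserve brackets of nonzero total degree and commute with the isometries of $\fh$. The image $\fb_v$ is a $\D_v$-submodule. If $v$ is coprime, then $H_*(M_v)\to W_v$ is an isomorphism onto $\fb_v$.
\end{theorem}

\subsection{Step 1}
We first let $\fB$ act on $V$. Let $\nu=w+l+jk$ with $w\in\Lambda$. A vector of $P_\nu$ killed by all $k_n$, $n>0$, contains no oscillators $l_{-n}$. Setting the $k_{-n}$ equal to zero maps it to a vector of $V_w$ of conformal weight $1-j$. This map preserves the contravariant forms, so it is injective by the no-ghost theorem. It is then bijective by \eqref{eq:p24}. Denote the inverse by $b\mapsto\widetilde b$. We obtain $V\cong\bigoplus_{(\nu,k)=1}\fB_\nu$.

For $\psi\in\widetilde V_{v+mk}$ with $v\in\Lambda$, define an operator $\sA(\psi)$ on $V$ by
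\[
(b',\sA(\psi)b)=(\widetilde b',Y(\psi,1)\widetilde b).
\]
If $\psi\in P_{v+mk}$, this is the adjoint action in $\fB$. So $\sA$ defines a representation of $\bigoplus_{(\nu,k)=0}\fB_\nu$. For $a\in V$, let $a_m$ denote the mode of $Y(a,z)$ that lowers the conformal weight by $m$.

\begin{lemma}\label{lem:A}
Let $a\in V_v$ and $\psi\in\widetilde V_{v+mk}$.
\begin{enumerate}
\item $\sA(a\otimes e^{mk})=a_m$, and $\sA(k_{-n}\psi)=(-1)^{n-1}\sA(\psi)$ for $n\geq1$.
\item $\sA((\widetilde L_{-1}+\widetilde L_0)\psi)=0$, and $\sA((\widetilde L_{-n}+2\widetilde L_{1-n}+\widetilde L_{2-n})\psi)=\delta_{n,2}\sA(\psi)$ for $n\geq2$.
\item $\sA(\psi)=a'_m$ for some $a'\in V_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $k_n$ with $n>0$ kill $\widetilde b$ and $\widetilde b'$, and $k_0$ acts on both by $1$. So inside a normally ordered product the field $k(z)$ may be replaced by $z^{-1}$. This gives (1).

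For (2), insert the Virasoro field times $z$, respectively times $z^2(z-1)^{1-n}$, and integrate around $z=1$. Move the contour to $0$ and $\infty$, and use that $\widetilde b$ and $\widetilde b'$ are primary of weight $1$.

We prove (3) for monomials, by induction on the number $q$ of oscillators $l_{-i}$. The case $q=0$ is (1). Let $\psi$ be a monomial with $q$ of them. Since $k_0\psi=0$, for $n\geq1$ we have
\[
\widetilde L_{-n-1}\psi=\sum_{i=1}^nk_{i-n-1}l_{-i}\psi+(\text{monomials with at most $q$ oscillators $l_{-i}$}).
\]
By (2), $\sA(\widetilde L_{-n-1}\psi)$ is a multiple of $\sA(\psi)$. By (1), the assertion therefore holds for $\sum_{i=1}^n(-1)^{n-i}l_{-i}\psi$. By induction on $n$, it holds for $l_{-n}\psi$.
\end{proof}

\subsection{Step 2}
We now define $\sigma$. Zhu's change of variable \cite[\S4.2]{Z} is an invertible operator $\sZ=\exp(\sum_{n>0}c_nL_n)$ with
\[
\sZ\, Y(a,z)\,\sZ^{-1}=Y(e^{zL_0}\sZ a,e^z-1).
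\]
It fixes primary vectors and sends the conformal vector $\omega$ to $\omega-\frac{c}{24}$. Here $c=24$. Put $a\{m\}=(\sZ a)_m$. Then $(Ta)\{0\}=0$, and
\begin{equation}\label{eq:cyl}
[a\{m\},b\{n\}]=\sum_{i\geq0}\frac{m^i}{i!}(a_{(i)}b)\{m+n\}.
\end{equation}

\begin{lemma}\label{lem:mod}
Let $v\neq0$, $a\in W_v$ and $f\in\D_v$. Then $(fa)\{0\}$ is a linear combination of iterated commutators of $a\{0\}$ with Heisenberg operators $\gamma_m$, the indices $m$ in each commutator having sum zero. Moreover, $a$ is determined by the restriction of $a\{0\}$ to $V_0$.
\end{lemma}
\begin{proof}
Put $\ch(\gamma,m)=\sum_{i\geq0}m^ip_i(\gamma)/i!$. By \eqref{eq:cyl}, commuting with $\gamma_m$ multiplies the state by $\ch(\gamma,m)$. If $\sum m_j=0$, then $\partial$ kills $\prod_j\ch(\gamma_j,m_j)$. We must show that these products span $\D_v$, modulo the elements of any fixed large degree.

Their span is a subalgebra. It is graded, because the $m_j$ can all be multiplied by an integer. For $m\geq0$ it contains
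\[
\ch(\gamma,m)\ch(\gamma_v,-1)^m=\big(e^{-mu}\ch(\gamma,m)\big)\big(e^u\ch(\gamma_v,-1)\big)^m .
\]
The series $e^u\ch(\gamma_v,-1)$ is $1$ plus terms of degree at least $2$. So the degree $i$ part of this product is a polynomial in $m$, whose coefficient of $m^i$ is the degree $i$ part of $e^{-u}\ch(\gamma,1)$. These elements generate $\D_v$, which proves the first assertion.

It follows that the $a$ with $a\{0\}V_0=0$ form a submodule of $W_v$. Every nonzero submodule contains $e^v$. But $e^v\{0\}$ acts on $V_0$ as a differential operator with nonzero symbol. So this submodule is zero.
\end{proof}

By Lemmas~\ref{lem:A}(3) and \ref{lem:mod}, each $\psi\in\fB_v$ determines a unique $\sigma(\psi)\in W_v$ with
\[
\sA(\psi)=\sigma(\psi)\{0\}.
\]
The map $\sigma$ preserves brackets by \eqref{eq:cyl}. It sends a primary vector of $V$ of weight $1$ to its own class. The vectors $\gamma_{-1}e^{mk}$ lie in $P_{mk}$ and act by $\gamma_m$, so $\fb_v$ is a submodule by Lemma~\ref{lem:mod}. Finally, $\sA(\psi)|_{V_0}$ involves only the Fock spaces with momenta in $\{0,v\}+\Z k+\Z l$. So $\sigma$ commutes with every $g\in O(\fh)$ such that $gv\in\Lambda$.

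\subsection{Step 3}
We compute the class $[S]=[M_\delta]\in V_\delta$. The universal sheaf is the structure sheaf of the diagonal. For $\gamma=(r,c,s)$ it gives $p_1(\gamma)=-c$ and $p_2(\gamma)=2(s-r)$ in $H^*(S)$. Let $\omega'$ be the conformal vector of the Heisenberg algebra of $H^2(S)$, of central charge $22$. Then
\begin{equation}\label{eq:S}
-[S]=(\omega'+\delta_{-2}-\delta^*_{-2})e^\delta=L_{-2}e^\delta-T(\delta^*_{-1}e^\delta).
\end{equation}

On the other hand, $\widetilde L_{-2}e^\delta=L_{-2}e^\delta+k_{-1}l_{-1}e^\delta$, and $e^\delta$ is primary of weight $0$. So Lemma~\ref{lem:A} gives
\[
\sA(l_{-1}e^\delta)=(e^\delta-L_{-2}e^\delta)_0 .
\]
We also have $\sZ L_{-2}e^\delta=L_{-2}e^\delta+\frac32Te^\delta-e^\delta$ and $(Te^\delta)_0=0$. Comparing with \eqref{eq:S}, we obtain
\begin{equation}\label{eq:photon}
\sigma(l_{-1}e^\delta)=[S].
\end{equation}

\subsection{Conclusion}
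Let $\mathcal I_n$ be the universal ideal sheaf over the Hilbert scheme $S^{[n]}$. Its class is $v_n=(1,0,1-n)$. Put $\psi_n=[\mathcal I_n,[S^{[n]}]]\in V_{-v_n}$.

The scheme $\Quot(\mathcal I_n,\delta)$ is the nested Hilbert scheme. It is smooth of the expected dimension $2n+2$, and has degree $n+1$ over $S^{[n+1]}$. The map $\rho$ sends the fundamental class in $\fg_\delta$ to a multiple of $[S]$, since $\tr$ is supported on $H_0(S)$. So by \eqref{eq:hecke}, $\psi_{n+1}$ is a multiple of $[S]_{(0)}\psi_n$. The vector $\psi_0=e^{-v_0}$ is primary of weight $1$. By \eqref{eq:photon} and induction, the class of $\psi_n$ lies in $\fb_{-v_n}$.

Applying $-1\in O(\fh)$, we get $[S^{[n]}]\in\fb_{v_n}$. Hence $\fb_{v_n}$ contains $\D_{v_n}[S^{[n]}]$. By Theorem~\ref{thm:markman} and Poincar\'e duality, this module is isomorphic to $H_*(S^{[n]})$. Its dimension is $p_{24}(n)$ \cite{Go}, which equals $\dim\fB_{v_n}$ by \eqref{eq:p24}. So $\sigma$ is injective on $\fB_{v_n}$, with image $H_*(S^{[n]})$.

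Every nonzero $v$ with $(v,v)\leq2$ is conjugate under $O(\fh)$ to some $v_n$, and $\fB_v=0$ if $(v,v)>2$. Together with Theorem~\ref{thm:markman}, this proves Theorem~\ref{thm:sigma}.\qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:4}
Put $\fr_v=\rho(\fg_v)\subset W_v$. We show in Steps 1--4 that $\fr_v\supset\fb_v$ for all $v\in\Lambda^+$, and then compare dimensions.

\subsection{Step 1}
We collect some ways of producing elements of $\fr_v$. Let $R_v\subset V_v$ be the annihilator of the ideal of $\D$ generated by $\fr_v^\perp\subset\D_v$. Equivalently, $R_v$ is spanned by the $T^i\dot a$ with $a\in\fr_v$. So $a\in R_v$ if and only if $a_{(j)}\in\fr_v[u]$ for all $j\geq0$. By \eqref{eq:comm},
\[
(a_{(i)}b)_{(j)}=\sum_n(-1)^n\binom in[a_{(i-n)},b_{(j+n)}].
\]
Theorem~\ref{thm:hom} then shows that $R=\bigoplus_v R_v$ is closed under all products $a_{(i)}b$ with $i\geq0$.

Let $\cN$ be the set of $v\in\Lambda^+$ with $\fr_v\neq0$. This condition is equivalent to $e^v\in R$.

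\begin{lemma}\label{lem:rules}
Let $v,w\in\Lambda^+$.
\begin{enumerate}
\item If $v\in\cN$ is coprime, then $\fr_v=\fb_v$.
\item If $v,w\in\cN$ and $(v,w)<0$, then $v+w\in\cN$.
\item If $v,w\in\cN$, $(w,w)=2$ and $(v,w)=-j<0$, then $v+jw\in\cN$.
\item Suppose $(w,w)=(v,w)=0$, $v\notin\C w$ and $\fr_w\supset\fb_w$. If $v\in\cN$, then $v+w\in\cN$. If $\fr_v\supset\fb_v$, then $\fr_{v+w}\supset\fb_{v+w}$.
\item Suppose that $v$ has positive rank and $\fr_\delta\supset\fb_\delta$. If $\fr_v\supset\fb_v$, then $\fr_{v+\delta}\supset\fb_{v+\delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The form $\tr$ is a nonzero multiple of the degree map on $H_0(M_v)$. Apply Theorem~\ref{thm:sigma}.

(2) We have $(e^v)_{(i)}e^w=\pm e^{v+w}$ for $i=-(v,w)-1\geq0$.

(3) The operators $(e^{\pm w})_{(0)}$ generate an integrable action of $\mathfrak{sl}_2$ on $V$ that commutes with $T$. So $(\ad e^w)^j:W_v\to W_{v+jw}$ is bijective.

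(4) Choose an isotropic $w^*\in\fh$ with $(w,w^*)=1$, and choose $\xi$ orthogonal to $w$ and $w^*$ with $(\xi,v)\neq0$. The vector $a=\xi_{-1}e^w$ is primary of weight $1$, so it lies in $\fb_w$. Grade the Fock spaces by the number of oscillators $w_{-i}$ minus the number of oscillators $w^*_{-i}$. The map $a_{(0)}:V_v\to V_{v+w}$ preserves the usual degree. It is $\pm(\xi,v)$ times the identity, plus terms that raise the new grading. So it is bijective, and so is $\ad a:W_v\to W_{v+w}$. This map sends $\fr_v$ into $\fr_{v+w}$. It sends $\fb_v$ into $\fb_{v+w}$, and these two spaces have the same dimension.

(5) Choose $\xi\in H^2(S,\C)$ with $(\xi,\xi)=1$, and put $a^\pm=\xi_{-1}e^{\pm\delta}\in\fB$. Their bracket acts on $\bigoplus_{j\in\Z}\fB_{v+j\delta}$ by the nonzero scalar $\pm(\delta,v)$. The operator $\ad a^+$ is locally nilpotent on this space, by \eqref{eq:p24}. In a module over the Weyl algebra, a locally nilpotent generator is surjective. So $\fB_{v+\delta}=[a^+,\fB_v]$.
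\end{proof}

\begin{lemma}\label{lem:base}
Let $v$ have rank $r$, and suppose that all semistable sheaves of class $v$ are stable. Let $K$ be a sheaf such that $K\oplus G_{m,d}$ is $r$-admissible for some $m$ large for $v$ and all $d\gg0$. Suppose that $\Quot(K,v)$ is nonempty, parametrizes only stable quotients, and has dimension $1-(v,v)+(v(K),v)$. Then $v\in\cN$.
\end{lemma}
\begin{proof}
The classical stack of stable sheaves is smooth of dimension $1-(v,v)$. Let $x\in\hg_v$ restrict to its fundamental class. The Quot scheme has the expected dimension, so $\pi^!x$ is a nonzero effective cycle. For $j\gg0$, the class $p_1(v(\cO(-jH)))$ is ample on the Quot scheme. Hence $\int\pi^!(fx)\neq0$ for some $f\in\D$. By Proposition~\ref{prop:res}, $\tr\neq0$.
\end{proof}

\subsection{Step 2}
We treat zero-dimensional sheaves. Since $\Quot(\cO,\delta)=S$, Lemmas~\ref{lem:base} and \ref{lem:rules}(1) give $\fr_\delta=\fb_\delta$. For $j\geq1$ put
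\[
\vartheta_j=A_je^{j\delta},\qquad A_j=\omega'+j\delta_{-2}-j^{-1}\delta^*_{-2}.
\]
The isometry $\delta\mapsto j\delta$, $\delta^*\mapsto\delta^*/j$ carries $-[S]$ to $\vartheta_j$, by \eqref{eq:S}. So $\vartheta_j$ generates the module $\fb_{j\delta}$, and $\vartheta_j\in R$ if $\fr_{j\delta}\supset\fb_{j\delta}$.

Let $n=i+j$. By Wick's theorem, the fourth order pole in $Y(\vartheta_i,z)\vartheta_j$ has coefficient $11+1+6(i/j+j/i)=6n^2/ij$, and
\[
(\vartheta_i)_{(1)}\vartheta_j=\Big(\frac jiA_j+\frac ijA_i+2\omega'+\frac{3n^2}{ij}(i\delta_{-2}+i^2\delta_{-1}^2)\Big)e^{n\delta}.
\]
Now $T(\delta_{-1}e^{n\delta})=(\delta_{-2}+n\delta_{-1}^2)e^{n\delta}$. So the right side equals $\frac{n^2}{ij}\vartheta_n$ modulo $TV$. By induction, $\fr_{n\delta}\supset\fb_{n\delta}$ for all $n\geq1$.

\subsection{Step 3}
We treat one-dimensional sheaves. Call an effective curve class $\beta$ \emph{good} if $(0,\beta,s)\in\cN$ for all $s$. If $\beta$ is good, then $\fr_v=\fb_v$ for the coprime classes $v=(0,\beta,s)$. These occur with arbitrarily negative $s$. Lemma~\ref{lem:rules}(4) with $w=\delta$ then gives $\fr_v\supset\fb_v$ for all $s$.

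If $\beta^2<-2$, then $\fb_v=0$. So it remains to show that $\beta$ is good when $\beta^2\geq-2$. We use standard facts on linear systems from \cite[Ch.~2]{Hu}.

Suppose first that $\beta$ is \emph{indecomposable}, that is, not a sum of two effective classes. Then every $C\in|\beta|$ is integral, and all pure sheaves with first Chern class $\beta$ are stable. Take $K=\cO(-jH)$ and $v=v(K|_C)$. Then $\Quot(K,v)=|\beta|$. Its dimension is $\beta^2/2+1$, as Lemma~\ref{lem:base} requires, so $v\in\cN$. Since $j$ is arbitrary, Lemma~\ref{lem:rules}(4) shows that $\beta$ is good. This includes the classes of smooth rational curves.

Suppose next that $\beta$ is big and nef, or is the fibre class $E$ of an elliptic fibration. Choose $D\in|\beta|$ that is a sum of curves with indecomposable classes. The divisor $D$ is numerically connected. So its summands can be ordered so that each has positive intersection with the sum of the preceding ones. By Lemma~\ref{lem:rules}(2), $\beta$ is good.

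Any other nef class is a multiple $nE$. It is good by induction on $n$. Indeed, write $(0,nE,s)=v+w$ with $w=(0,E,s')$ not proportional to $v$, and apply Lemma~\ref{lem:rules}(4).

Finally, suppose that $\beta$ is not nef. Then $\beta\cdot C=-j<0$ for some smooth rational curve $C$. The class $\beta'=\beta-jC$ is nonzero and has the same square as $\beta$, so one of $\pm\beta'$ is effective. If $-\beta'$ is effective, then $\beta$ is a part of the rigid divisor $jC$, and so $\beta=C$. Otherwise $\beta'$ is good by induction on the degree. As $\beta'\cdot C=j$, Lemma~\ref{lem:rules}(3) shows that $\beta$ is good.

\subsection{Step 4}
We treat sheaves of positive rank. Fix a line bundle $\mathcal L$ with first Chern class $c$. Fix $m$ with $(2m-1)H^2/2+c\cdot H>0$. Then $m$ is large for every class $(1,c,s)$.

Let $j\gg0$, and let $Z$ be a general set of $h^0(\cO(jH))+1$ points. It has the Cayley--Bacharach property for $|jH|$. So by \cite[Thm.~5.1.1]{HL} there is a locally free extension
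\[
0\to\mathcal L(-jH)\to K\to I_Z\otimes\mathcal L\to0 .
\]
Put $v=v(I_Z\otimes\mathcal L)$. We check the hypotheses of Lemma~\ref{lem:base}.

We have $H^0(I_Z(jH))=0$, so $\Hom(\mathcal L(-jH),K)=\C$. The kernel of any quotient of $K$ of class $v$ is isomorphic to $\mathcal L(-jH)$. Hence $\Quot(K,v)$ is the single point $I_Z\otimes\mathcal L$. Its expected dimension is $1+\chi(I_Z(jH))=0$.

It remains to see that $K\oplus G_{m,d}$ is $1$-admissible for $d\gg0$. An endomorphism of $K$ acts on $\mathcal L(-jH)$ by a scalar. After subtracting that scalar, it factors through a map $I_Z\otimes\mathcal L\to K$. This map extends to $\mathcal L$, and so it is zero. Thus $K$ is simple.

The rank one quotients of $K$ have degree bounded below. So by Lemma~\ref{lem:gap} there is no map $K\to G_{m,d}$ of rank one for $d\gg0$. The image of a map $G_{m,d}\to K$ of rank one lies in a line bundle $\mathcal L(-D)\subset K$ with $D\cdot H\leq mH^2+c\cdot H$. Either $D-jH$ is effective or zero, or $D$ is the class of a curve through $Z$. Both are impossible for $j\gg0$, since the curves of bounded degree form finitely many linear systems. Together with Lemma~\ref{lem:adm}, this proves admissibility.

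Hence $(1,c,s)\in\cN$ for arbitrarily negative $s$. By Lemma~\ref{lem:rules}(1) and (5), $\fr_v\supset\fb_v$ for every $v$ of rank one. In particular $(1,c,s)\in\cN$ for all $s\ll0$. By Lemma~\ref{lem:rules}(2) and induction on $r$, we get $(r,c,s)\in\cN$ for all $s\ll0$. Choose such an $s$ prime to $r$, and apply Lemma~\ref{lem:rules}(1) and (5) again. This gives $\fr_v\supset\fb_v$ for all $v$ of positive rank.

\subsection{Conclusion}
We claim that
\begin{equation}\label{eq:dim}
\dim\fg_v=\dim\fb_v\qquad(v\in\Lambda^+).
\end{equation}
For coprime $v$ this is Theorem~\ref{thm:sigma}. For $v=(0,\beta,s)$ with $\beta\neq0$, it then follows from Theorem~\ref{thm:input}(3).

In the remaining cases write $v=jv'$, with $v'$ primitive. By Theorem~\ref{thm:input}(1), we may compute $\dim\fg_v$ using a $v$-generic polarization. The description of the BPS Lie algebra in \cite{DHS} then reads as follows.
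\begin{itemize}
\item If $(v',v')>0$, then $\fg_v$ is a line for $(v,v)=2$, and is zero otherwise.
\item If $(v',v')=0$, then $\fg_v\cong H^*(M_{v'})$, of dimension $24$.
\item If $(v',v')<0$, then $\fg_v$ is the degree $j$ part of the free Lie superalgebra on $\bigoplus_iIH^*(M_{iv'})$.
\end{itemize}
The first two cases agree with \eqref{eq:p24}. In the third case we use \cite[Thm.~1.7]{PR}: up to locally trivial deformation, $M_{iv'}$ depends only on $i$ and $(v',v')$. The same is therefore true of its intersection Betti numbers. So $\dim\fg_v$ is unchanged if we replace $S$ by a K3 surface with Picard group $\Z h$, where $h^2=-(v',v')$, and $v'$ by $(0,h,1)$. That case has already been treated, so \eqref{eq:dim} holds.

By Steps 2--4, the image of $\rho:\fg_v\to W_v$ contains $\fb_v$. By \eqref{eq:dim}, $\rho$ is an isomorphism of $\fg_v$ onto $\fb_v$. In particular $\hg$ is purely even. Theorem~\ref{thm:A} now follows from Theorems~\ref{thm:hom} and \ref{thm:sigma}.\qed

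\begin{proof}[Proof of Corollary~\ref{cor:monster}]
The classes $(0,\beta,s)$ of a fixed slope span a lattice $\Gamma$ which embeds isometrically in $\NS(S)(-1)$. If $n$ is the Picard rank, the latter has signature $(n-1,1)$, and its discriminant group has at most $22-n$ generators. So it embeds in $\mathrm{II}_{25,1}$ by \cite[Cor.~1.12.3]{N}.

By Witt's theorem, the embedding of $\Gamma$ extends to an isometry $\widetilde\Lambda\otimes\C\cong\mathrm{II}_{25,1}\otimes\C$. The two sign cocycles on $\Gamma$ have the same commutator, so they are cohomologous. Hence the vertex subalgebras with momenta in $\Gamma$ are isomorphic, compatibly with the conformal vectors. The same then holds for their Lie algebras of physical states, and Theorem~\ref{thm:A} gives the result.
\end{proof}

\end{document}
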